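\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}

\begin{document}

\title[Uniqueness of complete Ricci flows]{Nonnegative Complex Sectional Curvature, Pseudolocality and the Uniqueness of Complete Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Much of the strength of the Ricci flow comes from the curvature conditions that it preserves. On a closed manifold these include nonnegative curvature operator \cite{H}, nonnegative isotropic curvature \cite{BS,Ng}, and nonnegative complex sectional curvature \cite{BS,NW}. They lead to the space form theorem of B\"ohm and Wilking \cite{BW}, to the differentiable sphere theorem of Brendle and Schoen \cite{BS}, and to the classification under positive isotropic curvature recently completed by Brendle and Tsiamis \cite{BT}. Each invariance proof rests on the maximum principle. On a noncompact manifold that principle needs a bound on the curvature of the solution, and a priori there is no such bound.

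Recall that a metric has \emph{nonnegative complex sectional curvature} if the complex multilinear extension of its curvature tensor satisfies
$$\Rm(Z,W,\bar Z,\bar W)\ge0\qquad\text{for all }Z,W\in T_pM\otimes\mathbb C.$$
Cabezas-Rivas and Wilking \cite{CW} showed that every complete metric of this kind is the initial value of a complete Ricci flow of the same kind. The metric may have unbounded curvature and may collapse at infinity, and they gave a solution whose curvature is unbounded at every time. Their construction passes to a subsequence. It does not tell us whether the solution is unique, or whether some other complete solution might lose the curvature condition.

We settle both questions in all dimensions. Throughout, a \emph{complete Ricci flow} is a smooth solution of $\partial_tg=-2\Ric$ on $M^n\times[0,T]$, with $M$ connected, such that each $g(t)$ is complete. Nothing is assumed about its curvature.

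\begin{theorem}\label{main}
Let $(M^n,g_0)$ be a complete manifold with nonnegative complex sectional curvature.
\begin{enumerate}
\item Every complete Ricci flow starting from $g_0$ has nonnegative complex sectional curvature for as long as it exists.
\item Any two complete Ricci flows starting from $g_0$ coincide on their common interval of existence.
\end{enumerate}
\end{theorem}

Together with \cite{CW}, this gives existence, uniqueness and invariance in this class with no auxiliary hypothesis. In particular the only complete Ricci flow starting from Euclidean $\R^n$ is the static one.

Uniqueness among solutions of bounded curvature is due to Chen and Zhu \cite{CZ}. Kotschwar \cite{K} and Lee \cite{Le} allow certain unbounded curvatures, and Flower \cite{F} treats flows from certain noncollapsed limit spaces. The theorems for arbitrary complete solutions that we know of are low dimensional. Topping \cite{T} proved uniqueness on surfaces. In dimension three B.-L. Chen \cite{Ch} proved (1), and proved (2) when $g_0$ has bounded curvature. His argument depends on the Hamilton--Ivey estimate, which has no general counterpart for $n\ge4$.

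Our substitute for that estimate is a pseudolocality theorem. Perelman \cite[\S10]{P} proved pseudolocality on closed manifolds, and it was extended to complete flows of bounded curvature in \cite{CTY,Lu}. We replace the curvature bound on the flow by a lower bound on the initial scalar curvature $R$.

\begin{theorem}\label{pseudo}
For every $n$ and $v>0$ there is $\e>0$ with the following property. Let $(M^n,g(t))$, $t\in[0,T]$, be a complete Ricci flow. Suppose that at time $0$
$$R\ge-r^{-2}\text{ on }M,\qquad|\Rm|\le r^{-2}\text{ on }B(x_0,r),\qquad\vol B(x_0,r)\ge vr^n.$$
Then $|\Rm|\le(\e r)^{-2}$ on $B_t(x_0,\e r)$ for $0\le t\le\min\{T,(\e r)^2\}$.
\end{theorem}

The proof follows Perelman's outline. His Harnack inequality for the conjugate heat kernel is not available to us, because the backward equation is hard to localize. In Section 2 we derive what is needed of it from a forward equation for $1$-forms, to which Chen's localization applies. Theorem \ref{pseudo} is proved in Section 3. In Section 4 we use it to limit the speed at which a second solution can deviate from a given one. In Section 5 we show that the solution of \cite{CW} has curvature at most $C(1+d)^2/t$ and injectivity radius at least $c\sqrt t/(1+d)$ at distance $d$ from a base point. These are exactly the rates at which no deviation can arrive from infinity. The last section treats other curvature conditions, and proves uniqueness for all initial metrics of bounded geometry.

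\section{An inequality for the conjugate heat kernel}

We write $\Box=\partial_t-\Delta$, and $d_t$, $B_t$ for distances and balls of $g(t)$. Unless stated otherwise, $C$ denotes a constant depending only on $n$. We use Shi's local derivative estimates \cite{Sh}, and the following facts from \cite[Lemma 8.3]{P}.
\begin{itemize}
\item[(D1)] If $|\Rm|\le r^{-2}$ on $B_t(o,r)$, then $\Box d_t(o,\cdot)\ge-C/r$ outside this ball.
\item[(D2)] If $|\Rm|\le r^{-2}$ along every minimizing $g(t)$-geodesic from $x$ to $y$, then $\partial_td_t(x,y)\ge-C/r$.
\end{itemize}
As usual, inequalities involving $d_t$ hold in the barrier sense, and hence in the sense of distributions. Fix a smooth nonincreasing function $\xi$ with $\xi=1$ on $(-\infty,1]$, $\xi=0$ on $[2,\infty)$, $(\xi')^2\le C\xi$ and $-\xi''\le C\xi$.

Let $g(t)$ be a complete Ricci flow and let $o\in M$. For $t$ near $t_1$ the metrics $g(t)$ are close to $g(t_1)$ on the compact ball $\overline{B_{t_1}(o,a+1)}$, so this ball contains $B_t(o,a)$. It follows that $d_t$ is locally Lipschitz in space and time, and that each set $\{(x,t):d_t(o,x)\le a\}$ is compact. In particular (D1) applies at all times with some fixed $r>0$. Let $\zeta\ge0$ be a smooth convex function which is constant on $[0,r]$ and is the identity near infinity. For a large constant $C_o$, depending on the flow, the function $\psi=\zeta(d_t(o,\cdot))+C_ot$ satisfies
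$$\psi\text{ is proper},\qquad|\nabla\psi|\le1,\qquad\Box\psi\ge0.$$
The next lemma is the localization argument of \cite{Ch}.

\begin{lemma}\label{mp}
Let $w$ be a smooth function on $M\times[s,T]$ that is bounded below at time $s$.
\begin{enumerate}
\item If $\Box w\ge aw^2-b$ with constants $a,b>0$, then $w$ is bounded below.
\item If $w$ is bounded below and $\Box w\ge0$, then $w\ge\inf w(\cdot,s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $A\ge1$ put $\phi=\xi(\psi/A)$. Then $\Box\phi\le C$ and $|\nabla\phi|^2\le C\phi$. At a negative minimum of $\phi w$ with $t>s$,
$$0\ge\phi\,\Box(\phi w)\ge a(\phi w)^2-b-C|\phi w|.$$
This bounds $\phi w$ from below independently of $A$, and (1) follows. For (2), the function $w+\e(\psi+t)$ attains its minimum, and can do so only at time $s$. Let $\e\to0$.
\end{proof}

Since $\Box R=2|\Ric|^2\ge\frac2nR^2$, a lower bound for $R$ at time $0$ is preserved. For the rest of this section we assume that there is such a bound.

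Fix $(\bar x,\bar t)$ with $\bar t>0$. The Dirichlet heat kernels of an exhaustion of $M$ increase to the minimal heat kernel $K$. Put
$$u(y,s)=K(\bar x,\bar t;y,s),\qquad d\nu_s=u(\cdot,s)\,dg_s.$$
Then $u>0$ and $\partial_su=-\Delta u+Ru$. By Lemma \ref{mp}(2) the minimal solution of the heat equation with initial value $1$ is identically $1$, so each $\nu_s$ is a probability measure. If $w$ is bounded below and $\Box w\ge q\ge0$, then
\begin{equation}\label{rep}
w(\bar x,\bar t)\ge\int w\,d\nu_s+\int_s^{\bar t}\!\!\int q\,d\nu_t\,dt.
\end{equation}
Indeed, we may add a constant to make $w$ nonnegative, and then compare with the Dirichlet problems.

Let $X_0$ be a smooth $1$-form with compact support. Solve
\begin{equation}\label{X}
\partial_tX=\Delta X-\Ric(X)\quad\text{on }M\times[s,\bar t],\qquad X(s)=X_0.
\end{equation}
Every solution of this equation satisfies
$$\Box|X|^2=-2|\nabla X|^2,\qquad\Box\dv X=2\langle\Ric,\nabla X\rangle.$$
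The second identity uses the contracted Bianchi identity. By the first, the solutions of the Dirichlet problems are bounded by $\sup|X_0|$. Passing to a limit, we obtain a bounded smooth solution of \eqref{X}. Set
$$Z=(\bar t-t)\Ric+\nabla X-\tfrac12g,$$
$$P=(\bar t-t)^2R+2(\bar t-t)\dv X-|X|^2-\tfrac n2(\bar t-t).$$
The two identities and $\Box R=2|\Ric|^2$ give
$$\Box P=2|Z|^2.$$

We do not know that $P$ is bounded below, so we consider $P_\e=P+\e R$ with $0<\e\le1$. Since $X$ is bounded and $\dv X=\operatorname{tr}Z-(\bar t-t)R+\frac n2$, the function $|P_\e|$ is at most a constant times $1+|Z|+|\Ric|$. Therefore
$$\Box P_\e=2|Z|^2+2\e|\Ric|^2\ge aP_\e^2-b$$
for some $a,b>0$. At time $s$ the function $P_\e$ is bounded below, so by Lemma \ref{mp}(1) it is bounded below at all later times. Apply \eqref{rep} to $P_\e$ and let $\e\to0$. With $\tau=\bar t-s$ we obtain
\begin{equation}\label{dual}
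\int\big(\tau^2R+2\tau\dv X_0-|X_0|^2\big)\,d\nu_s+\mathcal E(X)\le\tfrac n2\tau,
\end{equation}
where
$$\mathcal E(X)=|X|^2(\bar x,\bar t)+2\int_s^{\bar t}\!\!\int|Z|^2\,d\nu_t\,dt.$$
Now choose $X_0=-\tau\chi\,d\log u$, where $0\le\chi\le1$ has compact support. Integration by parts gives
$$\int\big(2\tau\dv X_0-|X_0|^2\big)\,d\nu_s=\tau^2\int(2\chi-\chi^2)\frac{|\nabla u|^2}u\,dg_s.$$
Letting $\chi$ increase to $1$, we arrive at the following statement.

\begin{proposition}\label{fisher}
Let $g(t)$ be a complete Ricci flow whose initial scalar curvature is bounded below. For $0<\tau\le\bar t$ put
$$I(\tau)=\int\Big(\frac{|\nabla u|^2}u+Ru\Big)dg_{\bar t-\tau},\qquad\Theta(\tau)=\tfrac n2\tau-\tau^2I(\tau).$$
Then $\Theta(\tau)\ge\inf\mathcal E(X)\ge0$. The infimum is taken over the smooth solutions of $\partial_tX=\Delta X-\Ric(X)$ on $M\times[\bar t-\tau,\bar t]$.
\end{proposition}

For bounded curvature, the inequality $I\le n/2\tau$ is a standard consequence of Perelman's monotonicity formula. See \cite{HN,Ba} for its role in regularity theory. The point of \eqref{dual} is that it needs no integration by parts at infinity.

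\section{Completeness implies pseudolocality}

We first show that curvature at $(\bar x,\bar t)$ forces $\Theta$ to be positive. No injectivity radius bound is involved.

\begin{lemma}\label{gap}
There are $\sigma,\beta\in(0,1)$, depending only on $n$, with the following property. In the setting of Proposition \ref{fisher}, suppose that $|\Rm|(\bar x,\bar t)=1$, and that $|\Rm|\le4$ on $B\times[\max\{0,\bar t-1\},\bar t]$, where $B=B_{\bar t}(\bar x,1)$.
\begin{enumerate}
\item If $\bar t\le\sigma$, then $\sup_B|\Rm|(\cdot,0)\ge\frac12$.
\item If $\bar t\ge\sigma$, then $\int_0^{\bar t}\tau^{-2}\Theta(\tau)\,d\tau\ge\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi=\xi(8d_t(\bar x,\cdot))$. For $\sigma$ small and $t\ge\bar t-\sigma$, this function is supported in $B_{\bar t}(\bar x,\frac12)$. It satisfies $|\nabla\chi|\le C$ and, by (D1), $\Box\chi\le C$. From $\Box|\Rm|^2\le-2|\nabla\Rm|^2+C$ we get $\Box(\chi^2|\Rm|^2)\le C$. This proves (1) if $\sigma$ is small. We now fix $\sigma$.

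For (2), let $\tau\ge\sigma/2$ and let $X$ be any solution on $[\bar t-\tau,\bar t]$. Both $\Ric$ and $\nabla X$ solve the Lichnerowicz heat equation $\partial_th=\Delta_Lh$, and $\Delta_Lg=0$. Hence $Z$ solves it too, so that
$$\partial_tZ=\Delta Z+\Rm*Z.$$
On $B_{\bar t}(\bar x,\frac12)\times[\bar t-\frac\sigma2,\bar t]$ the derivatives of $\Rm$ are bounded by Shi's estimates. Multiply $\chi$ by a function of time that vanishes at $\bar t-\frac\sigma2$ and equals $1$ at $\bar t$, and call the product $\chi$ again. For $k=0,1,2$,
$$\Box\big(\chi^{2k+2}|\nabla^kZ|^2\big)\le-\chi^{2k+2}|\nabla^{k+1}Z|^2+C\sum_{j\le k}\chi^{2j}|\nabla^jZ|^2.$$
For a large $a=a(n)$, the function $G=\sum_{k=0}^2a^{2-k}\chi^{2k+2}|\nabla^kZ|^2$ therefore satisfies $\Box G\le C|Z|^2$. It has compact support and vanishes at time $\bar t-\frac\sigma2$. Integrating against $u$, we find
$$|X|^2+|Z|^2+|\nabla^2Z|^2\le C\,\mathcal E(X)\qquad\text{at }(\bar x,\bar t).$$

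At time $\bar t$ we have $\nabla X=\frac12g+Z$. By the Ricci identity, up to a sign convention,
$$\Rm_{ijkl}X_l=\nabla_iZ_{jk}-\nabla_jZ_{ik}.$$
Differentiate once more and use $\nabla X=\frac12g+Z$ again. At $(\bar x,\bar t)$ this gives
$$\tfrac12=\tfrac12|\Rm|\le C\big(|\nabla^2Z|+|\Rm||Z|+|\nabla\Rm||X|\big)\le C\sqrt{\mathcal E(X)}.$$
By Proposition \ref{fisher}, $\Theta(\tau)\ge c(n)>0$ for $\sigma/2\le\tau\le\bar t$, and $\Theta\ge0$ for all $\tau$. This proves (2).
\end{proof}

The integral in (2) is invariant under parabolic rescaling.

\begin{proof}[Proof of Theorem \ref{pseudo}]
Let $\e_1>0$ be a small constant depending on $n$. Below, $o(1)$ denotes a quantity that tends to $0$ with $\e_1$, uniformly in the flow. By \cite{CGT}, the injectivity radius of $g(0)$ at $x_0$ is at least $c(n,v)r$. After replacing $r$ by a smaller definite multiple and rescaling, we may assume the following. The ball $B_0(x_0,1)$ is $(1+\e_1)$-bi-Lipschitz to the Euclidean unit ball, $|\Rm|\le1$ on it at time $0$, and $R\ge-1$ on $M\times[0,T]$. Writing $d_t=d_t(x_0,\cdot)$, it suffices to show that for a large $N=N(n)$,
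$$\big(\tfrac14-d_t\big)_+^2|\Rm|<N\qquad\text{for }t\le\min\{T,\e_1\}.$$
The left side is continuous and has compact support. Suppose that it first reaches $N$ at $(\bar x,\bar t)$, where $0<\bar t\le\e_1$.

\emph{Step 1: the curvature near $(\bar x,\bar t)$.} Put $\varrho=\frac14-d_{\bar t}(\bar x)$ and $Q=|\Rm|(\bar x,\bar t)=N\varrho^{-2}$. For $t\le\bar t$ we have $|\Rm|\le4Q$ on $\{d_t\le\frac14-\frac\varrho2\}$. Let $y\in B_{\bar t}(\bar x,Q^{-1/2})$ and $\max\{0,\bar t-Q^{-1}\}\le t\le\bar t$. As long as $y$ stays in that set, (D2) gives
$$d_t(y)\le d_{\bar t}(\bar x)+CQ^{-1/2}=\tfrac14-\varrho+C\varrho/\sqrt N.$$
For $N$ large, $y$ therefore never leaves the set. So Lemma \ref{gap} applies after rescaling by $Q$. Its first case would give a point of $B_0(x_0,\frac14)$ with $|\Rm|\ge Q/2>1$ at time $0$, which is impossible. Hence
\begin{equation}\label{deficit}
\int_0^{\bar t}\tau^{-2}\Theta(\tau)\,d\tau\ge\beta.
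\end{equation}

\emph{Step 2: a cutoff.} For $t\le\bar t$ we have $|\Rm|\le64N$ on $B_t(x_0,\frac18)$. By (D1), there are $C_1,C_2$ depending only on $n$ such that, for $\e_1$ small,
$$\phi=e^{C_2(\bar t-t)}\,\xi\big(3(d_t+C_1t)\big)$$
satisfies $\Box\phi\le0$. This function has compact support, is supported in $B_0(x_0,1)$ at time $0$, and equals $e^{C_2(\bar t-t)}$ near $(\bar x,\bar t)$. The integral $\int\phi\,d\nu_t$ is nonincreasing and tends to $1$ as $t\to\bar t$. Thus
\begin{equation}\label{mass}
1\le m:=\int\phi\,d\nu_0\le e^{C_2\bar t}.
\end{equation}

\emph{Step 3: a lower bound for the initial entropy.} Define
$$\eta(u)=u\log(1+u/\bar t),\qquad\mathcal H(t)=\int\phi\,\eta(u)\,dg_t.$$
We have $\eta\ge0$, $\eta''\le1/u$ and $0\le u\eta'-\eta\le u$. Since $R\ge-1$, with $\tau=\bar t-t$,
\begin{align*}
\mathcal H'(t)&=\int\eta\,\Box\phi\,dg_t+\int\phi\big(\eta''|\nabla u|^2+R(u\eta'-\eta)\big)\,dg_t\\
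&\le e^{C_2\tau}\big(I(\tau)+1\big)\le\frac n{2\tau}-\frac{\Theta(\tau)}{\tau^2}+C.
\end{align*}
Consequently
\begin{equation}\label{H}
\mathcal H(\bar t-\tau)\le\mathcal H(0)+\frac n2\log\frac{\bar t}\tau-\int_\tau^{\bar t}\frac{\Theta(\tau')}{\tau'^2}\,d\tau'+C\bar t.
\end{equation}

Next we let $\tau\to0$. Let $U$ be a small fixed ball about $\bar x$, and put
$$\lambda=d_{\bar t}(\bar x,\cdot),\qquad\gamma=(4\pi\tau)^{-n/2}e^{-\lambda^2/4\tau}.$$
For smooth $f$ with compact support, $\frac d{dt}\int f\,d\nu_t=\int\Box f\,d\nu_t$. This gives
$$\nu_{\bar t-\tau}(U)=1-O(\tau),\qquad\limsup_{\tau\to0}\frac1\tau\int_U\lambda^2\,d\nu_{\bar t-\tau}\le2n.$$
Also $\int_U\gamma\,dg_{\bar t-\tau}\to1$. On $U$ we use
$$\eta(u)\ge u\log(u/\bar t)\ge u\log(\gamma/\bar t)+u-\gamma,$$
and outside $U$ we use $\eta\ge0$. It follows that
$$\liminf_{\tau\to0}\Big(\mathcal H(\bar t-\tau)+\frac n2\log(4\pi e\tau)\Big)\ge\log\frac1{\bar t}.$$
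On the other hand $\eta(u)\le u\log(u/\bar t)+\bar t$, so
$$\mathcal H(0)\le\int\phi\,u\log u\,dg_0+m\log\frac1{\bar t}+C\bar t.$$
Combining these bounds with \eqref{deficit}, \eqref{mass} and \eqref{H}, we obtain
\begin{equation}\label{lower}
\int\phi\,u\log u\,dg_0\ge-\frac n2\log(4\pi e\bar t)+\beta-o(1).
\end{equation}

\emph{Step 4: an upper bound.} At time $0$ let $w=\sqrt{\phi u}$, so that $\int w^2=m$. Since $\phi\log\phi\ge\phi-1$ and $m\ge1$,
$$\int\phi\,u\log u\le\int w^2\log w^2.$$
Proposition \ref{fisher} gives $\int|\nabla u|^2/u\le\frac n{2\bar t}+1$. Since $|\nabla\sqrt\phi|\le C$, we get
$$4\bar t\int|\nabla w|^2\le\frac n2+o(1).$$
Domains in $B_0(x_0,1)$ satisfy the Euclidean isoperimetric inequality up to a factor $1+o(1)$. So the Schwarz symmetrization of $w$ on $\R^n$ obeys the same bound. The Euclidean logarithmic Sobolev inequality now gives
\begin{align*}
\int w^2\log w^2&\le\frac n2+o(1)-m\Big(\frac n2\log(4\pi\bar t)+n\Big)+m\log m\\
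&=-\frac n2\log(4\pi e\bar t)+o(1),
\end{align*}
where the last step uses \eqref{mass}. For $\e_1$ small this contradicts \eqref{lower}.
\end{proof}

\section{Pseudolocality implies uniqueness}

In the next theorem only one of the two solutions is assumed to satisfy any estimates. Objects belonging to $\bar g$ carry a bar.

\begin{theorem}\label{weakstrong}
Let $g(t)$ and $\bar g(t)$, $t\in[0,T]$, be complete Ricci flows on $M^n$ with the same initial metric, whose scalar curvature is at least $-1$. Suppose that for some $p\in M$ and $K\ge1$, with $\rho=1+\bar d_t(p,\cdot)$,
\begin{equation}\label{control}
|\overline{\Rm}|\le\frac{K\rho^2}t,\qquad\overline{\inj}\ge\frac{\sqrt t}{K\rho}\qquad\text{on }M\times(0,T].
\end{equation}
Then $g(t)=\bar g(t)$ for $t\le\min\{T,t_0\}$, where $t_0=t_0(n,K)>0$.
\end{theorem}

\begin{proof}
Let $V=V(n)\ge1$ be a large constant, to be chosen. Put $t_0=(200V^2K^2)^{-1}$, and assume $T\le t_0$. Fix a large number $A$, and define
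$$\Lambda=5KA,\qquad\Omega=\{(x,t):\bar d_t(p,x)\le2A\},\qquad r(t)=\frac{\sqrt{t+t_*}}\Lambda.$$
Here $t_*\in(0,T/2)$ is chosen as follows. By \eqref{control}, the bounds
\begin{equation}\label{scale}
|\overline{\Rm}|\le r(t)^{-2},\qquad\overline{\inj}\ge r(t)
\end{equation}
hold on $\Omega$ for $t\ge t_*$. The set $\Omega$ is compact and both flows are smooth. So for $t_*$ small, \eqref{scale} holds on all of $\Omega$, and in addition, on $\Omega\cap\{t\le2t_*\}$,
\begin{equation}\label{early}
|g-\bar g|\le\tfrac1{10},\qquad|\nabla^k\Rm|+|\bar\nabla^k\overline{\Rm}|\le r(t)^{-2-k}\quad(k\le5).
\end{equation}
Note that $r(t)\le1/\Lambda$.

Following Kotschwar \cite{K}, we compare the flows through the tensors
$$h=g-\bar g,\qquad B=\Gamma-\bar\Gamma,\qquad S_k=\nabla^k\Rm-\bar\nabla^k\overline{\Rm}\quad(k=0,1).$$
With norms taken in $\bar g(t)$ and $r=r(t)$, put
$$E=|h|+r|B|+r^2|S_0|+r^3|S_1|,\qquad D=\frac{A-\bar d_t(p,\cdot)}r-V\Lambda^2.$$
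We claim that
\begin{equation}\label{claim}
E<\tfrac1{10}e^{-D}\qquad\text{on }\{D\ge0\}.
\end{equation}
This implies the theorem. Indeed $V\Lambda^2r\le A/2$ by the choice of $t_0$. Hence at any fixed point $D\ge\Lambda(A/2-\bar d_t)\to\infty$ as $A\to\infty$, and so $h=0$ there.

Let $(x,t)$ be a point with $D(x,t)\ge0$, and write $r=r(t)$. Let $y\in\bar B_t(x,Lr)$ with $0<L\le4$, and let $s\ge0$ satisfy $0\le t-s\le r^2$. Then $r(s)\ge\frac9{10}r$, and
$$\Lambda^2\big(r-r(s)\big)\ge\frac{t-s}{2r},\qquad\bar d_s(p,y)\le\bar d_t(p,y)+\frac{C(t-s)}r.$$
The second inequality comes from (D2) and \eqref{scale}, and shows that $(y,s)$ stays in $\Omega$. For $V\ge4C$ it follows that
\begin{equation}\label{depth}
D(y,s)\ge D(x,t)-L+\frac{V(t-s)}{4r^2},
\end{equation}
whenever the right side is nonnegative. In particular the set $\{D\ge0\}$ shrinks as time increases.

At time $0$ we have $E=0$. If \eqref{claim} fails, there is therefore a point $(x,t)$, with $t>0$ and $D_0:=D(x,t)\ge0$, at which $E=\frac1{10}e^{-D_0}$, while $E\le\frac1{10}e^{-D}$ on $\{D\ge0\}$ up to time $t$. Again write $r=r(t)$.

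\emph{Step 1: regularity near $(x,t)$.} We show that there is $\e_0=\e_0(n)\in(0,1)$ such that, if $V\e_0\ge16$, the following holds. On $\bar B_t(x,r)\times[\max\{0,t-\frac12\e_0r^2\},t]$, the metrics $g(s)$, $\bar g(s)$ and $\bar g(t)$ are uniformly equivalent, and
\begin{equation}\label{reg}
|\nabla^k\Rm|+|\bar\nabla^k\overline{\Rm}|\le Cr^{-2-k}\qquad(k\le5).
\end{equation}

For $t\le2t_*$ this follows from \eqref{early}. Otherwise $s_0=t-\e_0r^2$ is positive. By \eqref{depth}, $E\le\frac1{10}$ on $\bar B_t(x,4r)$ at time $s_0$. Together with \eqref{scale}, this gives constants $c,v>0$, depending only on $n$, such that for every $y\in\bar B_t(x,2r)$ the metric $g(s_0)$ satisfies
$$|\Rm|\le(cr)^{-2}\text{ on }B_{s_0}(y,cr),\qquad\vol B_{s_0}(y,cr)\ge v(cr)^n.$$
Its scalar curvature is at least $-1\ge-(cr)^{-2}$ on all of $M$. If $\e_0$ is small, Theorem \ref{pseudo} gives $|\Rm|\le Cr^{-2}$ on $\bar B_t(x,2r)\times[s_0,t]$. The equivalence of the metrics follows, and Shi's estimates give \eqref{reg}.

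\emph{Step 2: two estimates for $E$.} Rescale so that $r=1$. For $0<\e\le\e_0/2$ put
$$s_1=\max\{0,t-\e\},\qquad\mathcal Q=\bar B_t(x,1)\times[s_1,t].$$
On $\mathcal Q$ the function $E$ is comparable to $|h|+|B|+|S_0|+|S_1|$. By \eqref{reg}, the time derivatives of $h$, $B$, $S_0$ and $S_1$ are bounded there. Hence
\begin{equation}\label{crude}
E(x,t)\le CE(x,s_1)+C\e.
\end{equation}

The evolution equations of the metric and of the connection also give
$$|\partial_th|+|\partial_tB|\le CE.$$
For $F=\nabla^k\Rm$ with $k=0,1$, we can write
$$\Delta F=\bar\Delta F+\bar\nabla_iU^i+B*g^{-1}*\nabla F,$$
where
$$U^i=(g^{ij}-\bar g^{ij})\nabla_jF+\bar g^{ij}(\nabla_j-\bar\nabla_j)F.$$
Subtracting the evolution equations of $\nabla^k\Rm$ and $\bar\nabla^k\overline{\Rm}$, we get
$$(\partial_t-\bar\Delta)S_k=\bar\nabla_iU^i+W,\qquad|U|+|W|\le CE.$$

Use normal coordinates for $\bar g(t)$ at $x$. By \eqref{scale} and \eqref{reg}, the metrics $\bar g(s)$ are bounded in $C^3$ on the ball of radius $\frac12$. Multiply a component of $S_k$ by a cutoff function in space. The product $f$ solves a uniformly parabolic scalar equation
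$$\partial_sf-\partial_i(a^{ij}\partial_jf)=\partial_i\tilde U^i+\tilde W,\qquad|\tilde U|+|\tilde W|\le CE,$$
with $a^{ij}$ bounded in $C^3$. Extend the coefficients to $\R^n$. The fundamental solution has bounded $L^1$ norm, and its gradient has $L^1$ norm at most $C(t-s)^{-1/2}$. We apply Duhamel's formula to $f$, and integrate the inequalities for $h$ and $B$ in time. The result is
\begin{equation}\label{fine}
E(x,t)\le C\sup_{\bar B_t(x,1)}E(\cdot,s_1)+C\sqrt\e\,\sup_{\mathcal Q}E.
\end{equation}
The constants in \eqref{crude} and \eqref{fine} do not depend on $\e$ or $V$.

\emph{Step 3: the contradiction.} If $s_1=0$, then $E(\cdot,s_1)=0$. Otherwise $t-s_1=\e$, and we can apply \eqref{depth}.

If $D_0\le1$, then \eqref{crude} and \eqref{depth} give
$$\frac1{10e}\le Ce^{-V\e/4}+C\e.$$
If $D_0\ge1$, then $D\ge D_0-1\ge0$ on $\mathcal Q$, and \eqref{fine} and \eqref{depth} give
$$e^{-D_0}\le Ce^{-D_0}\big(e^{-V\e/4}+\sqrt\e\big).$$
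Both inequalities are false if we first choose $\e=\e(n)$ small and then $V=V(n)$ large. This proves \eqref{claim}.
\end{proof}

\section{Complete Ricci flow preserves nonnegative complex sectional curvature}

Let $(M,g_0)$ be complete and noncompact, with nonnegative complex sectional curvature. We use the following result of Cabezas-Rivas and Wilking \cite[Theorem 1 and the discussion following it]{CW}. For some $T>0$ there is a complete Ricci flow on $M\times[0,T]$ which starts from $g_0$, has nonnegative complex sectional curvature, and satisfies the trace Harnack inequality
\begin{equation}\label{harnack}
\partial_tR+\frac Rt+2\langle\nabla R,Y\rangle+2\Ric(Y,Y)\ge0\qquad\text{for all }Y\text{ and all }t>0.
\end{equation}
This inequality is inherited from closed approximating flows, for which it is due to Brendle \cite{Br}.

We show that this solution satisfies \eqref{control} for a short time. In the two propositions below it is denoted by $g(t)$, and constants may depend on it. Fix $p\in M$ and put $\rho=1+d_t(p,\cdot)$. The sectional curvature is nonnegative, so $|\Rm|\le CR$ and distances are nonincreasing in time. The first estimate adapts an argument of Perelman \cite[\S7.2]{P}.

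\begin{proposition}\label{curv}
There is $K\ge1$ such that $|\Rm|\le K\rho^2/t$ on $M\times(0,T/2]$.
\end{proposition}

\begin{proof}
Let $t_1=T/2$. For $x\in M$ define
$$L(x)=\inf\int_{t_1}^T\big(R+|\dot\gamma|^2\big)\,dt,$$
where the infimum is over paths with $\gamma(t_1)=x$ and $\gamma(T)=p$. Since $R\ge0$ and $g(t)\ge g(T)$, minimizing sequences stay in a compact set. So a minimizer exists, and $L$ is locally Lipschitz.

A minimizer satisfies $2\nabla_{\dot\gamma}\dot\gamma=\nabla R+4\Ric(\dot\gamma)$. Along it, the function $q=R+|\dot\gamma|^2$ obeys
$$\frac{dq}{dt}=\partial_tR+2\langle\nabla R,\dot\gamma\rangle+2\Ric(\dot\gamma,\dot\gamma)\ge-\frac Rt\ge-\frac qt,$$
by \eqref{harnack}. Hence $tq$ is nondecreasing, and $L(x)\ge q(t_1)\,t_1\log2$.

By the first variation formula, $L$ has an upper support function at $x$ with gradient $-2\dot\gamma(t_1)$. Thus at time $t_1$ we have $R\le CL$ everywhere and $|\nabla L|^2\le CL$ almost everywhere. The second inequality says that $\sqrt L$ is Lipschitz. Therefore
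$$R(x,t_1)\le C\big(1+d_{t_1}(p,x)\big)^2.$$
Finally, \eqref{harnack} with $Y=0$ gives $tR(x,t)\le t_1R(x,t_1)$ for $t\le t_1$, and $d_{t_1}\le d_t$.
\end{proof}

\begin{proposition}\label{inj}
There are $c>0$ and $t_2>0$ such that $\inj\ge c\sqrt t/\rho$ on $M\times(0,t_2]$.
\end{proposition}

\begin{proof}
We first find constants $\varrho_0$ and $t_2\le\min\{1,T/2\}$ with the following property. If $t\le t_2$ and $d_0(p,x)\ge\varrho_0$, then $d:=d_t(p,x)\ge10$, and there is a point $q$ such that
\begin{equation}\label{far}
d_t(x,q)\ge\tfrac72d,\qquad\angle pxq\ge\tfrac{2\pi}3.
\end{equation}
The angle is measured in $g(t)$ between any two minimizing geodesics.

Let $\e>0$ be small, and put $\varrho=d_0(p,x)$. Long minimizing segments from $p$ subconverge to rays. So for $\varrho$ large, Toponogov's theorem gives a $g_0$-ray $\gamma$ from $p$ with $d_0(x,\gamma(\varrho))\le\e\varrho$. Take $q=\gamma(5\varrho)$. By Proposition \ref{curv} and (D2), the distances between $p$, $x$ and $q$ change by at most $C\varrho\sqrt t$ up to time $t$. For $t_2$ small they are therefore within $2\e\varrho$ of $\varrho$, $4\varrho$ and $5\varrho$. Toponogov's theorem for $g(t)$ now gives \eqref{far}.

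Fix $t\le t_2$, and let $x$ minimize $\rho\cdot\inj$ on a closed $g(t)$-ball centered at $p$. Suppose that the minimum is less than $c\sqrt t$. The injectivity radius is bounded below on compact subsets of space-time. So for $c$ small we have $d_0(p,x)\ge\varrho_0$, and \eqref{far} is available.

By Proposition \ref{curv}, geodesics from $x$ have no conjugate points up to length $\sqrt t/(2\sqrt K\rho(x))$. If $c\le1/(4\sqrt K)$, Klingenberg's lemma gives a geodesic loop at $x$ of length $l=2\inj(x)\le1$ whose endpoints are not conjugate. This loop extends to a smooth family of geodesic loops based at nearby points. We denote their length by $l$ also. Then $\inj\le l/2$ near $x$, so $x$ minimizes $\rho l$ locally within the ball.

Let $u_1,u_2$ be the unit vectors at $x$ that point into the two ends of the loop. Let $e_p,e_q$ be the initial directions of minimizing geodesics from $x$ to $p$ and to $q$. Along the loop, $d_t(q,\cdot)$ has second derivative at most $1/(3d)$ in the support sense, by Hessian comparison and \eqref{far}. It takes the same value at the two ends. Its initial derivative at each end is therefore at least $-l/(6d)$, and the first variation formula gives
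$$\langle u_1+u_2,e_q\rangle\le\frac l{3d}.$$

Now move $x$ in the direction $-e_q$. The derivative of $l$ is $\langle u_1+u_2,e_q\rangle$. The derivative of $\rho$ is at most $\langle e_p,e_q\rangle\le-\frac12$, so we remain in the ball. The derivative of $\log(\rho l)$ is at most
$$\frac1{3d}-\frac1{2(1+d)}<0.$$
This contradicts the choice of $x$. Since the ball was arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For closed $M$, part (1) is proved in \cite{BS,NW} and part (2) is classical. Let $M$ be noncompact. By Propositions \ref{curv} and \ref{inj} and Theorem \ref{weakstrong}, we have the following statement.
\begin{itemize}
\item[$(*)$] A complete Ricci flow whose initial metric has nonnegative complex sectional curvature agrees for a positive time with the solution of \cite{CW}.
\end{itemize}
Let $g(t)$ be a complete Ricci flow starting from $g_0$. Let $[0,t_1]$ be the largest interval on which it has nonnegative complex sectional curvature. This interval is closed by continuity. If the flow continued past $t_1$, then $(*)$ applied to the complete metric $g(t_1)$ would enlarge the interval. This proves (1).

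Similarly, two complete flows from $g_0$ agree on a largest closed interval $[0,t_1]$. If both continued past $t_1$, then by (1) and $(*)$ both would agree for a further time with one and the same solution starting from their common value at $t_1$. This proves (2).
\end{proof}

\section{Generalization}

The curvature estimate of Section 5 is strong enough to restore Hamilton's maximum principle. Let $\mathcal C$ be a closed convex $O(n)$-invariant cone of algebraic curvature operators that is preserved by the ODE $\frac d{dt}\Rm=\Rm^2+\Rm^\#$.

\begin{corollary}
Let $g(t)$ be a complete Ricci flow whose initial metric has nonnegative complex sectional curvature. If $\Rm\in\mathcal C$ at time $0$, then $\Rm\in\mathcal C$ at all times. In particular, in every dimension, every complete Ricci flow preserves nonnegative curvature operator.
\end{corollary}

\begin{proof}
We may assume that $M$ is noncompact. As above, it suffices to treat a short time interval, on which $|\Rm|\le K\rho^2/t$ by $(*)$ and Proposition \ref{curv}. The distance $\ell$ from $\Rm$ to $\mathcal C$ satisfies $\ell\le|\Rm|$, and $\Box\ell\le C|\Rm|\ell$ in the barrier sense where it is positive \cite{H}.

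Define $A$, $\Lambda$ and $r=r(t)$ as in Section 4, so that $|\Rm|\le r^{-2}$ on $\{d_t(p,\cdot)\le2A\}$. Let $\zeta$ be smooth and convex, with $\zeta=2$ on $[0,1]$ and $\zeta(s)=s$ for $s\ge3$. Put
$$\hat d=r\,\zeta\big(d_t(p,\cdot)/r\big),\qquad D=\frac{A-\hat d}r-V\Lambda^2,\qquad w=r^{-2}e^{-D}.$$
By (D1), $\Box\hat d\ge-C/r$. Since $r'/r=1/(2\Lambda^2r^2)$, on $\{D\ge0\}$ we get
$$\Box D\le\big(C-\tfrac V2\big)r^{-2},\qquad\Box w\ge\big(\tfrac V2-C\big)r^{-2}w.$$
We have $\ell\le w$ at time $0$ and on $\{D=0\}$. For $V=V(n)$ large, the maximum principle gives $\ell\le w$ on $\{D\ge0\}$. At any fixed point with $0<t\le(200V^2K^2)^{-1}$, we have $w\to0$ as $A\to\infty$. Hence $\ell=0$ there.
\end{proof}

Finally, Theorem \ref{weakstrong} requires no sign on the curvature. It therefore removes the curvature bound on one of the two solutions in the theorem of Chen and Zhu \cite{CZ}, for noncollapsed initial data.

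\begin{corollary}
Let $(M^n,g_0)$ be complete, with bounded curvature and positive injectivity radius. Let $\bar g(t)$, $t\in[0,T]$, be a complete solution of bounded curvature starting from $g_0$, as constructed by Shi \cite{Sh}. Then every complete Ricci flow starting from $g_0$ coincides with $\bar g(t)$ on their common interval of existence.
\end{corollary}

\begin{proof}
The metrics $\bar g(t)$ are uniformly equivalent to $g_0$ and have uniformly bounded curvature. By \cite{CGT}, their injectivity radii are uniformly positive. After a rescaling, their scalar curvature is at least $-1$. So \eqref{control} holds for a short time after any starting time in $[0,T)$. By Theorem \ref{weakstrong}, the largest interval $[0,t_1]$ on which the two flows agree is the whole common interval.
\end{proof}

\end{document}
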